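\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ii}{\mathfrak{i}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\supp}{supp}

\title{On $\omega$-categorical groups and Cross varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

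\begin{document}
\maketitle

\begin{abstract}
We prove that every $\omega$-categorical group satisfies exactly the same laws as some finite group, confirming a conjecture of Wilson. Equivalently, its finite subgroups have chief factors of bounded order and Sylow subgroups of bounded class. It follows that such a group is an extension of a nilpotent group by a subdirect product of finite groups of bounded order. The main tool is a linear configuration resembling the shattered boxes from the theory of $n$-dependence.
\end{abstract}

\section{Introduction}

The structure theory of $\omega$-categorical groups goes back to Wilson \cite{Wilson} and Apps \cite{Apps}. The known examples are built from nilpotent groups and Boolean powers of finite groups. Wilson conjectured that every $\omega$-categorical group generates a \emph{Cross variety}, that is, a variety generated by a finite group (see \cite[Section 1.4]{dElbee}). We prove this.

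\begin{theorem}\label{main}
Every $\omega$-categorical group generates the same variety as some finite group.
\end{theorem}

Earlier work gives this conclusion under additional hypotheses which force the group to be nilpotent-by-finite. These include stability \cite{BCM}, the absence of the strict order property \cite{Macpherson}, NIP with finitely satisfiable generics \cite{Krupinski}, and finite burden \cite{DW}. For soluble groups see \cite{AM}. For $p$-groups the theorem amounts to nilpotency, which is another conjecture of Wilson. He proved it in the soluble case, using the work of Cherlin on nilrings \cite{Cherlin}. Recently d'Elb\'ee \cite{dElbee} proved it for $4$-Engel groups of odd exponent, and d'Elb\'ee and Traustason \cite{dET} for $p$-groups whose $3$-generated subgroups have class less than $p$. The general statement also requires control of chief factors, and of Sylow subgroups which need not be definable.

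Our main tool resembles a configuration in the paper of Chernikov, Palacin and Takeuchi on $n$-dependence \cite{CPT}. There the failure of $2$-dependence is described by the shattering of large boxes $A_0\times A_1$: every subset of the box is cut out by a single element. This alone is compatible with $\omega$-categoricity, as the random $3$-hypergraph shows. In Section \ref{sec:prelim} we observe that if a box is shattered \emph{linearly}, in a ring, then three elements determine its size. The invariant which detects it is a chain of the kind used by Cherlin \cite{Cherlin}. We build such boxes twice.

In Section \ref{sec:p} we build them in a quotient of a group ring. This eliminates perfect $p$-groups from the characteristic series of Wilson and Apps.

In Section \ref{sec:orbits} we build them in permutation modules, and deduce that an $\omega$-categorical group acting on a space with enough uniformly definable subsets has orbits of bounded size.

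In Section \ref{sec:modules} we apply this to spaces of irreducible representations. We obtain a bound on the composition factors of every definable module, and Theorem \ref{main} follows in Section \ref{sec:end}. Two lemmas on finite groups are left to the Appendix.

\section{Cross groups and shattered boxes}\label{sec:prelim}

\subsection{$\omega$-categorical groups}

Our $\omega$-categorical structures are countable, possibly finite. \emph{Definable} means definable in $M^{\rm eq}$ for an $\omega$-categorical $M$, over finitely many parameters, which we add to the language when convenient. By the Ryll-Nardzewski theorem, invariant subsets of definable sets are definable, and definable groups are $\omega$-categorical and uniformly locally finite. Also, an $\Aut(M)$-invariant function on a $\emptyset$-definable set takes finitely many values. We refer to this as \emph{uniformity}.

We write $[x,y]=xyx^{-1}y^{-1}$, and $\Delta(H)$ for the augmentation ideal in a group ring of $H$. An abelian subgroup normalized by $H$ is a $\Z H$-module by conjugation, so that $(h-1)k=[h,k]$.

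By a \emph{Boolean power} we mean the group $B$ of locally constant, compactly supported functions $X\to F$. Here $F$ is a non-abelian finite simple group, and $X$ is the Cantor space, possibly with one point removed. The normal closure of $f\in B$ consists of all functions supported in $\supp f$. So the maximal normal subgroups of $B$ are the kernels of the evaluations, and $\Aut(B)$ acts on $X$ by homeomorphisms, compatibly with supports.

\begin{fact}[\cite{Wilson,Apps}]\label{WA}
\begin{enumerate}
\item Every $\omega$-categorical group has a finite characteristic series in which each factor is finite, elementary abelian, a Boolean power, or a characteristically simple perfect $p$-group.
\item Every soluble $\omega$-categorical $p$-group is nilpotent.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite{KN}, see also \cite[Chapter 5]{Neumann}}]\label{KN}
Let $\mathfrak C(e,m,c)$ be the class of groups of exponent dividing $e$ whose chief factors have order at most $m$ and whose nilpotent sections have class at most $c$. It is a variety, and each of its subvarieties is generated by a finite group.
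\end{fact}

We call a group \emph{Cross} if it lies in some $\mathfrak C(e,m,c)$. Thus a locally finite group of finite exponent is Cross if and only if its finite subgroups have chief factors of bounded order and Sylow subgroups of bounded class. Boolean powers are Cross. So is a central extension of a Cross group, provided it has finite exponent.

\begin{example}
Let $p,q,r$ be distinct primes. Theorem \ref{main} implies that an $\omega$-categorical group has as sections only finitely many groups from each of the following families.
\begin{enumerate}
\item The groups $C_p\wr C_p^n$, which have unbounded class.
\item The groups $C_p\wr(C_q\wr C_r^n)$. These have abelian Sylow subgroups, but unbounded abelian chief factors.
\item The groups $A_5\wr C_r^n$, which have unbounded non-abelian chief factors.
\end{enumerate}
\end{example}

\begin{lemma}\label{envelope}
Every finite soluble subgroup $H$ of a Boolean power $B$ of $F$ lies in a soluble subgroup definable over $|F|$ elements.
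\end{lemma}
\begin{proof}
The subgroup $H_x=\{h(x):h\in H\}$ is a locally constant function of $x$, trivial outside a compact set. Choose $f_1,\dots,f_{|F|}\in B$ with $\{f_i(x):i\le |F|\}=H_x$ for all $x$. The group $\{f\in B: f(x)\in H_x\text{ for all }x\}$ is soluble. It consists of those $f$ for which every maximal normal subgroup contains some $ff_i^{-1}$. So it is invariant under the automorphisms fixing the $f_i$.
\end{proof}

\subsection{Linearly shattered boxes}

\begin{definition}
A \emph{linear box of size $n$} in a ring $R$ is a family of elements $\theta_{ij},\rho_i,\rho'_j,\xi_j,y_i$ $(1\le i,j\le n)$ such that
\[
\rho_l\theta_{ij}=\delta_{li}\xi_j,\qquad \theta_{ij}\rho'_l=\delta_{jl}y_i,\qquad \rho_1y_1\ne0 .
\]
\end{definition}

For $E\subseteq\{1,\dots,n\}^2$ put $\theta_E=\sum_{(i,j)\in E}\theta_{ij}$. Then $\rho_i\theta_E\rho'_j$ equals $\rho_1y_1$ if $(i,j)\in E$, and $0$ otherwise. So the formula $uxu'\neq0$ shatters the box $\{\rho_i\}\times\{\rho'_j\}$ in the sense of \cite[Section 3]{CPT}. We need two of the sets $E$, the diagonal and the subdiagonal.

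For $\alpha,\beta,y\in R$, let $\ell(\alpha,\beta,y)$ be the least $k\geq 1$ for which there are $x_1,\dots,x_k\in R$ with
\[
y=\alpha x_1,\qquad \beta x_i=\alpha x_{i+1}\quad(i<k),\qquad \beta x_k=0,
\]
and $\infty$ if there is none.

\begin{lemma}\label{box}
Given a linear box of size $n$, let $\alpha=\sum_{i\le n}\theta_{ii}$ and $\beta=\sum_{i<n}\theta_{i+1,i}$. Then $\ell(\alpha,\beta,y_1)=n$.
\end{lemma}
\begin{proof}
The elements $x_j=\rho'_j$ form a chain of length $n$. For $i<n$ we have $\rho_i\alpha=\xi_i=\rho_{i+1}\beta$. So a chain of length $k<n$ would give
\[
\rho_1y_1=\rho_1\alpha x_1=\rho_2\beta x_1=\rho_2\alpha x_2=\dots=\rho_{k+1}\beta x_k=0.\qedhere
\]
\end{proof}

\section{Characteristically simple $p$-groups}\label{sec:p}

\begin{theorem}\label{pgroups}
Every characteristically simple $\omega$-categorical $p$-group is abelian.
\end{theorem}

In this section $G$ is a counterexample. It is perfect and centreless. If $S\ne\{1\}$ is an $\Aut(G)$-invariant subset containing $1$, then $S$ generates $G$. By uniformity, $G$ is then the set $S^k$ of products of $k$ elements of $S$, for some $k$. We first find an abelian normal subgroup of $G$, and then use it to build linear boxes.

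\subsection{Centralizers of free generators}

Let $\Phi$ be the free group on $x_1,x_2,\dots$ in the variety generated by $G$. Let $\bar a=(a_i)$ be a sequence in an elementary extension of $G$, and let $K$ be an abelian subgroup of that extension normalized by all the $a_i$. Fix $w\in\Phi$. For $k\in K$ define $D_jk\in K$ by
\[
w(a_1,\dots,a_{j-1},ka_j,a_{j+1},\dots)=(D_jk)\,w(\bar a).
\]
These are the Fox derivatives \cite{Fox}. Since $K$ is abelian,
\begin{equation}\label{fox1}
w(k_1a_1,k_2a_2,\dots)=\Big(\prod_jD_jk_j\Big)w(\bar a).
\end{equation}

\begin{lemma}\label{fox}
Suppose that $w$ commutes with $x_l$. Then $[a_l,D_jk]=1$ for $j\ne l$, and $[a_l,D_lk]=[w(\bar a),k]$.
\end{lemma}
\begin{proof}
Put $s=w(\bar a)$ and $d=D_jk$. If $j\neq l$, both $s$ and $ds$ commute with $a_l$. If $j=l$, then $s$ commutes with $a_l$ and $ds$ commutes with $ka_l$. In module notation this gives $d+sk=k+a_ld$.
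\end{proof}

\begin{lemma}
The centralizer $C_\Phi(x_1)$ is nilpotent.
\end{lemma}
\begin{proof}
Let $e$ bound the class of the $2$-generated subgroups of $G$. Let $\bar a$ be a sequence in a finite subgroup $H\le G$, and let $K$ be a maximal abelian normal subgroup of $H$, so that $C_H(K)=K$. Put $L=\{w(\bar a):w\in C_\Phi(x_1)\}$. Each $s\in L$ commutes with $a_1$, and $(s-1)K\subseteq(a_1-1)K$ by Lemma \ref{fox}. Hence $\Delta(L)^eK\subseteq(a_1-1)^eK=0$, and $\gamma_e(L)\le K$.

As $H$ is arbitrary, any two values in $G$ of a word $v\in\gamma_e(C_\Phi(x_1))$ commute. These values generate an abelian characteristic subgroup, which is trivial. So $v=1$.
\end{proof}

For a non-empty finite set $A$ of free generators, $C_\Phi(A)$ is non-trivial, since $\langle A\rangle$ is a finite $p$-group. Its class is a non-increasing function of $|A|$, so it has a constant value $c\ge1$ for $|A|\ge n_0$. For $n\ge n_0$ choose $1\ne w_n\in\gamma_c(C_\Phi(x_1,\dots,x_n))$. Then
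\begin{equation}\label{central}
w_n\in Z(C_\Phi(A))\quad\text{whenever }A\subseteq\{x_1,\dots,x_n\}\text{ and }|A|\ge n_0 .
\end{equation}
There are only finitely many invariant subsets of $G$. So a single set $S\neq\{1\}$ is the set of values of $w_n$ in $G$ for infinitely many $n$. We fix $S$, and $N$ such that $G=S^{N-1}$. The elements of $S$ will play the role of Kostrikin's thick sandwiches \cite{Kostrikin}.

\begin{definition}
A \emph{tower} is a group $T=K_m\cdots K_1$ in an elementary extension of $G$, where each $K_i$ is an abelian subgroup normalized by $G$ and by $K_1,\dots,K_{i-1}$.
\end{definition}

\begin{lemma}\label{thick}
If $T$ is a tower and $s\in S$, then $[T,s]$ is abelian.
\end{lemma}
\begin{proof}
Write $s=w_n(\bar a)$ with $\bar a$ in $G$ and $n\ge n_0+m$. Let $Y_i$ be the set of values $v(\bar b)$ such that:
\begin{itemize}
\item $v\in\Phi$ commutes with at least $n-i$ of $x_1,\dots,x_n$;
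\item $\bar b$ is a sequence in $\langle G,K_1,\dots,K_i\rangle$ with $b_j=a_j$ for $j\le n$.
\end{itemize}
Then $s\in Y_0\subseteq Y_1\subseteq\cdots$. Let $v(\bar b)\in Y_{i-1}$ and $k\in K_i$. By \eqref{fox1},
\[
kv(\bar b)k^{-1}=\Big(\prod_jD_j[k,b_j]\Big)v(\bar b).
\]
The $j$-th factor is a value of $v_jv^{-1}$, where $v_j$ is obtained from $v$ by replacing $x_j$ with an unused generator beyond $x_n$. This word commutes with every generator other than $x_j$ with which $v$ commutes. Hence $kY_{i-1}k^{-1}\subseteq\langle Y_i\rangle$, and all $T$-conjugates of $s$ lie in $\langle Y_m\rangle$.

Now let $v(\bar b)\in Y_m$. After renaming the generators beyond $x_n$ in $v$, we may evaluate $v$ and $w_n$ on a common sequence. So $s$ commutes with $v(\bar b)$ by \eqref{central}. Thus the $T$-conjugates of $s$ generate an abelian group, which contains $[T,s]$.
\end{proof}

\subsection{Nilpotent ideals}

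Let $T=K_m\cdots K_1$ be a tower, and let $\cA$ be the subring of $\End(K_m)$ generated by the image of $T$. The group $G$ acts on $\cA$ by conjugation. In this subsection $gx$ denotes the result of this action on $x\in\cA$. Let $I_g$ be the ideal of $\cA$ generated by $(g-1)\cA$.

\begin{lemma}\label{ideals}
Let $s\in S$.
\begin{enumerate}
\item $I_s^2=0$. For every $g\in G$, the ideal $I_g$ lies in a sum of $N-1$ such ideals, so $I_g^N=0$.
\item There are $a_1,\dots,a_N\in G$ such that, for each $j\le N$, the ideal $I_s$ lies in the ideal generated by the elements $(a_j-1)\kappa$, where $\kappa\in\cA$ is fixed by all $a_l$ with $l\ne j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1): The subgroup $K_m\cap[T,s]$ is normal in $T$. The ideal $I_s$ maps $K_m$ into it, and annihilates it by Lemma \ref{thick}. For the rest, note that $I_{gh}\subseteq I_g+I_h$.

(2): Write $s=w_n(\bar a)$ with $n\ge N$. The ideal $I_s$ is generated by the elements $[s,k]-1$ with $k\in\bigcup_iK_i$. By Lemma \ref{fox}, $\kappa=D_jk$ is fixed by $a_l$ for $l\neq j$, and $(a_j-1)\kappa=([s,k]-1)\kappa$ in $\cA$. Finally, $\kappa$ is a unit.
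\end{proof}

\begin{proposition}\label{nilideal}
Let $\nu=N^{3N}$. For every tower and every $g\in G$ we have $\big(\sum_{h\in G}hI_g\big)^\nu=0$.
\end{proposition}
\begin{proof}
Put $I_g^{(k)}=\sum_{h\in S^k}hI_g$. We show by induction on $k$ that its $N^{3k+1}$-th power vanishes for all $g$. The case $k=0$ is Lemma \ref{ideals}(1), and the case $k=N-1$ gives the proposition.

Let $k\geq1$ and $s\in S$. Take $a_1,\dots,a_N$ from Lemma \ref{ideals}(2), and put $J=\sum_lI_{a_l}^{(k-1)}$. By the inductive hypothesis and Lemma \ref{ideals}(1), it suffices to show that $(I_s^{(k)})^N\subseteq J$. So, for $j\le N$, let $h_j=s_{j1}\cdots s_{jk}$ with $s_{ji}\in S$, let $z_j\in\cA$, and let $\kappa_j\in \cA$ be fixed by all $a_l$ with $l\ne j$. We must show that
\begin{equation}\label{goal}
\prod_{j=1}^N\big(h_j(a_j-1)\kappa_j\big)z_j\in J .
\end{equation}

Extend scalars to the commutative ring $\Lambda=\Z[\varepsilon_{li}:l\le N,\ i\le k]/(\varepsilon_{li}^2)$. In $\Lambda G$ put
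\[
u_l=\prod_{i=1}^k\big(1+\varepsilon_{li}(s_{li}-1)\big),\qquad g_l=u_la_lu_l^{-1},\qquad r=g_1\cdots g_N .
\]

\begin{claim}
$\prod_{j}\big((r-1)\kappa_j\big)z_j=0$.
\end{claim}
\begin{proof}[Proof of the claim]
For $E\subseteq\{1,\dots,N\}$, let $\pi_E$ be the linear extension to $\Lambda G$ of the diagonal action of $G$ on $(\Lambda\otimes\cA)^{\otimes E}$, the tensor power over $\Lambda$. Let $\mu_E$ be the linear map sending $\bigotimes_{j\in E}y_j$ to $y_1z_1\cdots y_Nz_N$, where $y_j=\kappa_j$ for $j\notin E$. The identity
\[
\sum_E(-1)^{N-|E|}\mu_E\Big(\pi_E(t)\bigotimes_{j\in E}\kappa_j\Big)=0
\]
holds for $t\in G$, because $I_t^N=0$. By linearity it holds for $t=r$. It remains to see that $\pi_E(r)$ may be replaced by $r^{\otimes E}$.

Let $\mathcal N_E$ be spanned by the pure tensors having two entries in the same ideal $I_{s'}$, for some $s'\in S$. It is killed by $\mu_E$. It is invariant under $\pi_E(\Lambda G)$, since $S$ is closed under conjugation. So the set of $t\in\Lambda G$ for which $\pi_E(t)-t^{\otimes E}$ has image in $\mathcal N_E$ is closed under products. This set contains $G$. It also contains $1\pm\varepsilon_{li}(s'-1)$ for $s'\in S$, because modulo $\mathcal N_E$ the operator $s'^{\otimes E}-1$ is the sum of the actions of $s'-1$ on the separate entries. Hence it contains $r$.
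\end{proof}

Put $\varepsilon_l=\prod_i\varepsilon_{li}$. For $y\in\Lambda\otimes I_{a_l}$ we have $u_ly\equiv\varepsilon_lh_ly$ modulo $\Lambda\otimes J$, since all other terms of $u_l$ involve fewer than $k$ elements of $S$. As $r-1=\sum_l(g_l-1)g_{l+1}\cdots g_N$, we get
\[
(r-1)\kappa_j\equiv\sum_l\varepsilon_l\,h_l(a_l-1)u_l^{-1}g_{l+1}\cdots g_N\kappa_j .
\]
Substitute this into the claim and expand. A non-zero term uses each $l$ exactly once, say $l=\sigma(j)$ in the $j$-th factor. It is then divisible by all the $\varepsilon_{li}$, so their other occurrences may be set to $0$. Apart from $\varepsilon_l$, the $j$-th factor becomes $h_l(a_l-1)a_{l+1}\cdots a_N\kappa_j$, which vanishes for $l>j$. Only $\sigma=\mathrm{id}$ remains, and this gives \eqref{goal}.
\end{proof}

\subsection{Abelian normal subgroups}

\begin{proposition}\label{abelian}
$G$ has a non-trivial abelian normal subgroup.
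\end{proposition}
\begin{proof}
Suppose not, and fix $g\ne1$. Let $P$ be minimal among the non-trivial $g$-definable normal subgroups of $G$ contained in the normal closure of $g$. Then $P$ is perfect, so $\Delta=\Delta(P)\subseteq\Z P$ satisfies $\Delta^2=\Delta$. We construct a tower contradicting Proposition \ref{nilideal}.

An \emph{external module} over $G$ is an abelian subgroup $K$ of a countable elementary extension of $G$ which is normalized by $G$. Its \emph{index} is the least $n\ge0$ such that $\Delta(h-1)^n\Delta K=0$ for all $h\in P$. The index is finite, because $2$-generated subgroups have bounded class. It is positive exactly when $\Delta K\ne0$.

There are external modules of positive index. Indeed, fix non-commuting $h_1,h_2\in P$. They cannot both centralize a maximal abelian normal subgroup of a finite subgroup containing them. By compactness, some elementary extension has an element which commutes with its $G$-conjugates, but not with both $h_i$. Let $n$ be the least positive index of an external module.

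\begin{claim}\label{faithful}
For each $1\ne z\in P$, some external module has a $\Z G$-subquotient on which $z$ acts non-trivially and $(h-1)^n=0$ for all $h\in P$.
\end{claim}
\begin{proof}[Proof of the claim]
For $K$ of index $n$ consider $\Delta K/\{u\in\Delta K:\Delta u=0\}$. It is killed by each $(h-1)^n$, and $P$ acts on it non-trivially. The intersection of the kernels of $P$ on all these modules is normal in $G$ and invariant under $\Aut(G/g)$. So it is trivial.
\end{proof}

\begin{claim}\label{step}
Let $G^*\succeq G$ be countable, and let $W\le G^*$ be an external module over $G$ with $\Delta W=W\ne0$. Then there is an external module $K$ over $G^*$ with $\Delta\,\Delta(W)\,\Delta K\ne0$.
\end{claim}
\begin{proof}[Proof of the claim]
The index of $W$ is at least $n$. So there are $h,h'\in P$ and $z_0\in W$ such that $z_1=(h-1)^{n-1}z_0$ does not commute with $h'$. Let $P^*$ be the subgroup of $G^*$ defined by the formula for $P$. It contains $W=[P,W]$. Apply Claim \ref{faithful} to $(G^*,g)\cong(G,g)$. We obtain $K$, with a subquotient $V$ on which $[h',z_1]$ acts non-trivially and $(f-1)^n=0$ for all $f\in P^*$.

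We compute in the image of $\Z[WP]$ in $\End(V)$. Let $\cM=\Delta(W)\Z P$, a two-sided ideal. If the claim fails for $K$, then $\Delta\cM\Delta=0$. Since $W=[P,W]$, the ideal $\cM$ is generated by the elements
\[
fz-zf=(f-1)(z-1)-(z-1)(f-1)\qquad(f\in P,\ z\in W).
\]
Hence $\cM\subseteq\Delta\cM+\cM\Delta+\cM\Delta\cM$, and therefore $\Delta\cM^2=\cM^2\Delta=0$.

For $f\in P$ and $z\in W$, compare $(zf-1)^n=0$ with $(f-1)^n=0$. This gives
\[
\sum_{i+j=n-1}(f-1)^i(z-1)f(f-1)^j\in\cM^2 .
\]
Multiplying by $\Delta$ on either side, we get
\[
\Delta(f-1)^{n-1}(z-1)=0,\qquad (z-1)(f-1)^{n-1}\Delta=0 .
\]
For $\delta\in\Delta$, the map $z\mapsto\delta(z-1)$ is additive on $W$, and it sends $fzf^{-1}$ to $\delta f(z-1)$. Hence $\delta(z_1-1)=\delta(h-1)^{n-1}(z_0-1)=0$. Symmetrically, $(z_1-1)\delta=(z_0-1)(h^{-1}-1)^{n-1}\delta=0$. So $z_1$ and $h'$ commute on $V$, a contradiction.
\end{proof}

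Start with an external module $K_1$ of positive index, and $W_1=\Delta K_1$. Applying Claim \ref{step} along an elementary chain, we get a tower $T=K_{\nu+1}\cdots K_1$ in which each $W_{i+1}=\Delta\,\Delta(W_i)\,\Delta K_{i+1}$ is non-zero. Let $U=[T,P]$. By induction $W_i\le\gamma_i(U)$, so $\gamma_\nu(U)$ acts non-trivially on $K_{\nu+1}$.

On the other hand, the ideal $I=\sum_{h\in G}hI_g$ of $\cA$ contains $I_f$ for all $f\in P$. So the image of $U$ lies in $1+I$, and the image of $\gamma_\nu(U)$ lies in $1+I^\nu=\{1\}$.
\end{proof}

\subsection{Boxes in the group ring}

The bound on principal ideals used below is the group analogue of the passage from toastie Lie algebras to $k$-strong ones in \cite[Lemma 2.7]{dET}.

\begin{proof}[Proof of Theorem \ref{pgroups}]
Let $\mathfrak a\subseteq\Z G$ be the common annihilator of the abelian normal subgroups of $G$. As $G$ is centreless, Proposition \ref{abelian} gives $\Delta(G)\not\subseteq\mathfrak a$. An $\Aut(G)$-invariant ideal containing one element $g-1\neq0$ contains $\Delta(G)$. So by Zorn's lemma, $\mathfrak a$ extends to an invariant ideal maximal among those not containing $\Delta(G)$. Let $R$ be the quotient ring, and $\Delta$ the image of $\Delta(G)$ in it. Then $\Aut(G)$ acts on $R$, we have $\Delta^2=\Delta\ne0$, and every non-zero invariant ideal of $R$ contains $\Delta$. Moreover, $G$ embeds in $R^\times$.

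Write $(g)$ for the ideal of $R$ generated by $g-1$, and $S_0$ for the union of the abelian normal subgroups of $G$. If $A$ and $K$ are abelian and normal, then $A$ centralizes the normal subgroup $[A,K]$. So $\Delta(A)R\Delta(A)=0$ in $R$. In particular $(b)^2=0$ for $b\in S_0$, and $a\mapsto a-1$ is additive on $A$. Since $G=S_0^k$ for some $k$, there is a largest $d\geq1$ such that $(a)^d\ne0$ for some $a\in G$.

Fix $n$. For $\bar a\in G^n$, let $J(\bar a)$ be the ideal spanned by the products in $R$ having $d$ designated factors equal to $a_l-1$, for each $l\le n$. Then $J(\bar a)(a_l)=(a_l)J(\bar a)=0$. Since $\sum_a(a)^d\supseteq\Delta$, we also have $\sum_{\bar a}J(\bar a)\supseteq\Delta^n=\Delta$. For $a\in G$ and $y\in R$ put
\[
\partial_ay=aya^{-1}-y=\big((a-1)y-y(a-1)\big)a^{-1}.
\]

\emph{Step 1. For $\rho\in J(\bar a)$ and $b\in S_0$ there are $\rho_1,\dots,\rho_n\in R$ such that, for all $y,z\in R$,}
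\begin{equation}\label{duals}
\rho_i\,z\,\partial_{a_l}y=\delta_{il}\,\rho\,z\,\partial_by,\qquad
(\partial_{a_l}y)\,z\,\rho_i=\delta_{il}\,(\partial_by)\,z\,\rho .
\end{equation}
We may assume that $\rho$ is a single product. Let $-\rho_i$ be the sum of the $d$ products obtained by replacing one designated factor $a_i-1$ with $b-1$. For $l\neq i$ we have $\rho_iz(a_l-1)\in(a_l)^{d+1}=0$.

Next, in $\rho z(a_i-1)$, replace the last factor and the $d$ designated factors $a_i-1$ by
\[
a_ib-1=(a_i-1)+(b-1)+(a_i-1)(b-1).
\]
The result lies in $(a_ib)^{d+1}=0$. In its expansion, a non-zero term contains $b-1$ at most once and $a_i-1$ at most $d$ times. So it has $b-1$ in one of the $d+1$ places and $a_i-1$ in the others. This gives $\rho_iz(a_i-1)=\rho z(b-1)$. The first identity in \eqref{duals} follows, since the trailing factors $a_i^{-1}$ and $b^{-1}$ may be dropped, by $J(\bar a)(a_i)=0$ and $(b)^2=0$. The second is proved in the same way.

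\emph{Step 2. The set $Q=\{q\in G: q-1\in J(\bar a)\text{ for some }\bar a\in G^n\}$ generates $G$.}
It is invariant, so we only need $Q\ne\{1\}$. Some $J(\bar a)$ is non-zero. Hence some product $t\in\Z G$, of group elements and of $d$ factors $a_l-1$ for each $l$, lies outside $\mathfrak a$. So $t$ sends an element $c$ of an abelian normal subgroup to some $q\ne1$. Then $q-1$ is obtained from $c-1$ by conjugations and $d$ applications of each $\partial_{a_l}$. Thus $q-1\in J(\bar a)$.

\emph{Step 3. The box.} As $G$ is centreless and generated by $S_0$, there are $b,b',c\in S_0$ with $[b,[b',c]]\ne1$. Put
\[
\theta(a,a')=[a,[a',c]]-1=\partial_a\partial_{a'}(c-1).
\]
The invariant ideal $\{x:\Delta x\Delta=0\}$ does not contain $\Delta$, so it is zero. Hence $\Delta\theta(b,b')\Delta\ne0$. By Step 2, the elements $q-1$ with $q\in Q$ generate $\Delta$ as a right ideal. So there are $\bar a,\bar a'\in G^n$, $\rho\in J(\bar a)$ and $\rho'=q-1\in J(\bar a')$ with $\rho\,\theta(b,b')\rho'\ne0$. Apply Step 1 to $(\rho,b)$ and to $(\rho',b')$. The resulting $\rho_i$ and $\rho'_j$ form a linear box with
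\[
\theta_{ij}=\theta(a_i,a'_j),\qquad\xi_j=\rho\,\theta(b,a'_j),\qquad y_i=\theta(a_i,b')\rho' .
\]
All the elements $1+\theta_{ij}$ lie in the abelian normal closure of $c$, so every $1+\theta_E$ lies in $G$. By Lemma \ref{box}, the invariant function
\[
(g_1,g_2,g_3,g_4)\mapsto\ell\big(g_1-1,\ g_2-1,\ (g_3-1)(g_4-1)\big)
\]
on $G^4$ takes the value $n$. As $n$ was arbitrary, this contradicts uniformity.
\end{proof}

\begin{corollary}\label{series}
Every $\omega$-categorical group has a finite characteristic series whose factors are finite, elementary abelian, or Boolean powers.
\end{corollary}

\section{Bounded orbits}\label{sec:orbits}

Let $G$ be a $\emptyset$-definable group in $M$, and let $\Gamma=\Aut(M)$. We have to consider actions of $G$ on spaces which are not themselves definable.

\begin{definition}
A \emph{tame $G$-space} is a Hausdorff space $X$ on which $G\rtimes\Gamma$ acts by homeomorphisms, together with a $G\rtimes\Gamma$-invariant family $\cC$ of subsets of $X$, such that:
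\begin{enumerate}
\item $\cC$ is a $\Gamma$-equivariant image of a $\emptyset$-definable set;
\item if $U$ is a neighbourhood of $x\in X$, and $g_1,\dots,g_n\in G$ send $x$ to distinct points, then there is $C\in\cC$ with $x\in C\subseteq U$ and $\bigcup_{i\in E}g_iC\in\cC$ for all $E\subseteq\{1,\dots,n\}$.
\end{enumerate}
\end{definition}

The members of $\cC$ need not be open. Tameness passes to invariant subspaces, by taking traces, and to definable subgroups, after naming parameters.

\begin{theorem}\label{orbits}
The orbits of $G$ on a tame $G$-space are finite of bounded size.
\end{theorem}
\begin{proof}
\emph{Elementary abelian groups.} Suppose that $G$ is abelian of prime exponent $r$ and that the orbits are unbounded. Given $n$, there are $x\in X$ and a subgroup $B$ with basis $b_1,\dots,b_n,b'_1,\dots,b'_n$ which meets the stabilizer of $x$ trivially. Choose $C\in\cC$ containing $x$ whose $B$-translates are pairwise disjoint and have all their unions in $\cC$. Let $f\colon X\to\F_r$ be its characteristic function. Then $\F_rB$ embeds in the commutative ring $R_f=\F_rG/\Ann(f)$.

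Put $t_i=b_i-1$ and $\rho=\prod_it_i^{r-1}$. Let $\rho_l$ be the same product with the exponent of $t_l$ lowered by one. Since $t_i^r=0$, we have $\rho_lt_i=\delta_{li}\rho$. Define $t'_j,\rho',\rho'_l$ in the same way from the $b'_j$. As $\rho\rho'\ne0$, the elements
\[
\theta_{ij}=t_it'_j,\qquad\xi_j=\rho t'_j,\qquad y_i=t_i\rho'
\]
give a linear box of size $n$ in $R_f$. Let $\alpha,\beta$ be as in Lemma \ref{box}.

The quadruple of functions $(f,\alpha f,\beta f,y_1f)$ determines the ring $R_f$ and its elements $\alpha,\beta,y_1$, in a $\Gamma$-equivariant way. So its $\Gamma$-orbit determines $\ell(\alpha,\beta,y_1)=n$. But the set where one of these four functions takes a given non-zero value is a union of $B$-translates of $C$. Thus the quadruple is given by $4(r-1)$ members of $\cC$, and there are only finitely many orbits of such tuples. This is a contradiction.

\emph{Extensions.} Suppose that the theorem holds for a $\emptyset$-definable normal subgroup $N$ and for $G/N$. Then $X$ is the union of finitely many invariant subspaces $X_m=\{x:|Nx|=m\}$. We check that $X_m/N$ is Hausdorff. Let $x,y\in X_m$ lie in different $N$-orbits, and write $Nx=\{g_1x,\dots,g_mx\}$ with $g_i\in N$. Choose open neighbourhoods $U$ of $x$ and $U'$ of $y$ in $X_m$ such that $g_1U,\dots,g_mU,U'$ are pairwise disjoint. The orbit of any $x'\in U$ is $\{g_1x',\dots,g_mx'\}$, so $NU\cap NU'=\emptyset$. With the images of the traces of $\cC$, the quotient $X_m/N$ is therefore a tame $G/N$-space. Hence the theorem holds for $G$. In particular it holds for soluble groups.

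\emph{Boolean powers.} By Lemma \ref{envelope}, the soluble case and uniformity, the orbits of finite soluble subgroups have size at most some $b$. Let $H\le G$ be finite, $x\in X$, and $r$ a prime. The $r$-part of $|Hx|$ equals $|Px|$, for a Sylow $r$-subgroup $P$ of $H$ containing one of the stabilizer of $x$ in $H$. So $|Hx|\le b^e$, where $e$ is the exponent of $G$. By local finiteness, $|Gx|\le b^e$.

The general case now follows from Corollary \ref{series}.
\end{proof}

\section{Definable modules}\label{sec:modules}

Let $k$ be a finite field of characteristic $p$.

\begin{definition}
For a finite group $H$, a $kH$-module is \emph{$b$-bounded} if its simple subquotients have dimension at most $b$, and it is annihilated by $\Delta(P)^b$ for every $p$-subgroup $P\le H$. A module over a locally finite group is \emph{bounded} if, for some $b$, it is $b$-bounded over every finite subgroup.
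\end{definition}

\begin{theorem}\label{modules}
Let $G$ be a group and $V$ a $kG$-module, both definable, together with the action, in an $\omega$-categorical structure. Then $V$ is bounded.
\end{theorem}

The proof is a definable version of Clifford theory. A finite extension of $k$ affects neither the hypothesis nor the conclusion. So we always assume that $k$ is a splitting field for all finite sections of the group under consideration, which is possible since that group has finite exponent.

\begin{remark}\label{closure}
Sums and subquotients of $b$-bounded modules are $b$-bounded, and extensions of bounded modules are bounded.

Moreover, if $[H:H_1]\le m$ and $kH_1u$ is $b$-bounded over $H_1$, then $kHu$ is $(m!\,b)$-bounded over $H$. Indeed, $kHu$ is $b$-bounded over the normal core $H_2$ of $H_1$, being the sum of the translates of $kH_2u$. A simple $kH$-module is a sum of at most $m!$ simple $kH_2$-modules, and $\Delta(P)^{m!}\subseteq\Delta(P\cap H_2)kP$ for a $p$-subgroup $P$.
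\end{remark}

\subsection{Homogeneous modules}

Let $G$, $V$ and a normal subgroup $N$ of $G$ be $\emptyset$-definable. Let $\ii_d$ be the ideal of elements of $kN$ which vanish in all representations of dimension at most $d$. Thus $\ii_0=kN$. For $d\ge1$ we view $kN/\ii_d$ as a ring of locally constant matrix-valued functions on the profinite space $\Hom(N,\GL_d(k))$.

An irreducible representation in this space has finite image, so it is irreducible on some finite subgroup. Let $X$ be the space of equivalence classes of irreducible representations of dimension $d$. It is Hausdorff, and has a basis of compact open sets
\[
U(L,x)=\{y\in X: y|_L\cong x|_L\},
\]
where $L\le N$ is finite and $x|_L$ is irreducible. Both $G$ and $\Gamma$ act on $X$ through their actions on $N$.

Choose an idempotent of $kL$ acting as $1$ on $x|_L$ and as $0$ on the other simple $kL$-modules. In a $d$-dimensional representation of $N$, it acts as $1$ if the class of the representation lies in $U(L,x)$, and as $0$ otherwise. Hence the characteristic function of any compact open $U\subseteq X$ is a central idempotent $e_U$ of $kN/\ii_d$.

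\begin{definition}
The module $V$ is \emph{homogeneous over $N$} (of degree $d$) if $\ii_dV=0$ and every $v\in V$ satisfies $v=e_Uv$ for some compact open $U\subseteq X$. In this case we put
\[
\supp v=\{x\in X: e_Uv\ne0\text{ for every compact open }U\ni x\}
\]
and $X_V=\bigcup_{v\in V}\supp v$.
\end{definition}

Supports are compact, $\supp(e_Uv)=U\cap\supp v$, and only $0$ has empty support. If $N$ is an abelian $p'$-group, then every module is homogeneous of degree $1$.

\begin{lemma}\label{spectrum}
If $V$ is homogeneous over $N$, then the orbits of $G$ on $X_V$ have bounded size.
\end{lemma}
\begin{proof}
By Theorem \ref{orbits}, it suffices to check that the supports make $X_V$ a tame $G$-space. Let $x\in\supp v$, and let the points $g_ix$ be distinct. Choose an arbitrarily small compact open $U\ni x$ with the $g_iU$ pairwise disjoint, and put $C=\supp(e_Uv)$. Then $\bigcup_{i\in E}g_iC$ is the support of $\sum_{i\in E}g_ie_Uv$.
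\end{proof}

\begin{lemma}\label{filtration}
Suppose that $N$ is Cross and $V$ is bounded over $N$. Then $V$ has a finite series of $\emptyset$-definable $kG$-submodules such that each factor $W$ is homogeneous over $N$, and all $G$-orbits on $X_W$ have the same finite size.
\end{lemma}
\begin{proof}
All the submodules below are invariant under $G\rtimes\Gamma$, hence definable.

Let $V$ be $b$-bounded over the finite subgroups of $N$. By Lemma \ref{loewy} there is $t$ with $J(kH)^tV=0$ for all finite $H\le N$, where $J$ denotes the Jacobson radical. Let $r_1,\dots,r_t\in\ii_b$. By K\"onig's lemma, for a large enough finite $H\le N$ they vanish in all representations of $H$ of dimension at most $b$. So each of them maps $J(kH)^iV$ into $J(kH)^{i+1}V$. Hence $\ii_b^tV=0$. Passing to factors, we may assume that $\ii_dV=0$ for some $d\geq 1$.

An element $r\in\ii_{d-1}^2$ vanishes in every reducible representation of dimension $d$. So the classes of those in which it does not vanish form a compact open set $U\subseteq X$, and $r=e_Ur$ modulo $\ii_d$. Thus $\ii_{d-1}^2V$ is homogeneous. The factors $V/\ii_{d-1}V$ and $\ii_{d-1}V/\ii_{d-1}^2V$ are killed by $\ii_{d-1}$. By induction on $d$, we may assume that $V$ is homogeneous.

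The set $X_j=\{x\in X:|Gx|>j\}$ is open. Put $V_j=\{v:\supp v\subseteq X_j\}$. Then $V_0=V$, and $V_j=0$ for large $j$ by Lemma \ref{spectrum}. The factor $V_{j-1}/V_j$ is homogeneous. It is killed by $e_U$ for every compact open $U\subseteq X_j$, so its supports lie in $X_{j-1}\setminus X_j$.
\end{proof}

\subsection{Reduction to a central subgroup}

For $u\in V$, let $N_u$ be the largest normal subgroup of $N$ fixing $u$. Let $V_u$ be the space of vectors fixed by $N_u$, and put
\[
G_u=\{g\in G:[g,N]\subseteq N_u\}.
\]
These are definable over $u$. The set $G_u$ is a subgroup containing and normalizing $N_u$, so $G_u/N_u$ acts on $V_u$. Moreover, $G_u/N_u$ is a central extension of a subgroup of $G/N$, with kernel $(G_u\cap N)/N_u$.

\begin{lemma}\label{local}
Suppose that $V$ is homogeneous over $N$ of degree $d$, and that all $G$-orbits on $X_V$ have size $j$. If $V_u$ is bounded over $G_u/N_u$ for every $u\in V$, then $V$ is bounded over $G$.
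\end{lemma}
\begin{proof}
By uniformity, one bound serves all the $V_u$. Let $H\le G$ be finite. By Remark \ref{closure}, it suffices to show that $V$ is spanned by vectors $u$ such that
\begin{equation}\label{index}
[H:H\cap G_u]\le j\,|\GL_d(k)|.
\end{equation}

Take a point of $X_V$, represented by a homomorphism $x\colon N\to\GL_d(k)$. Let $H_1$ be the stabilizer of this homomorphism in $H$. Its index is at most $j\,|\GL_d(k)|$. Let $g_1=1,g_2,\dots,g_j\in G$ send $x$ to pairwise inequivalent representations. Choose a finite subgroup $L\le N$ normalized by $H$, so large that $x|_L$ is irreducible and the translates $g_iU$ of $U=U(L,x)$ are pairwise disjoint.

Represent a point of $U\cap X_V$ by a homomorphism $y$ with $y|_L=x|_L$. Its $G$-orbit consists of the classes of the $g_iy$, so this orbit meets $U$ only once. For $h\in H_1$, the homomorphism $hy$ agrees with $y$ on $L$. Its class therefore lies in $U$, and so $hy\cong y$. An intertwining matrix commutes with $y(L)$, hence is scalar. Thus $hy=y$.

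It follows that, for $h\in H_1$ and $a\in N$, the function $e_U([h,a]-1)$ is supported on a compact open subset of $X$ disjoint from $X_V$. So it annihilates $V$. Hence the normal subgroup $[H_1,N]$ of $N$ fixes every $u\in e_UV$, and $H_1\le G_u$ for such $u$. Every support is covered by finitely many such sets $U$, so every vector is a sum of vectors satisfying \eqref{index}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modules}]
Call a definable group $Q$ \emph{good} if the theorem holds, in the given structure, for every definable $G$ admitting a definable homomorphism to $Q$ with central kernel. We show that every definable group is good. In each step, $G$ is such a group and $V$ is a definable $kG$-module.

\emph{Extensions.} Suppose that a definable $Q_0\trianglelefteq Q$ is good and Cross, and that $Q/Q_0$ is good. The preimage $N$ of $Q_0$ in $G$ is Cross, and $V$ is bounded over $N$. By Lemma \ref{filtration}, we may assume that $V$ is homogeneous over $N$ with orbits of constant size. Each $G_u/N_u$ maps to $Q/Q_0$ with central kernel, so each $V_u$ is bounded. Lemma \ref{local} shows that $Q$ is good.

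\emph{Abelian groups.} If $Q$ is abelian, then $G$ is nilpotent of class at most $2$, and $G=G_p\times G_{p'}$. The group $V\rtimes G_p$ is nilpotent by Fact \ref{WA}(2), which gives the required bound for $p$-subgroups. A normal $p$-subgroup acts trivially on a simple module. So we may assume that $G$ is a $p'$-group, and it remains to bound the dimension of a simple submodule $W\subseteq V$ for a finite subgroup $H$.

Let $Z=Z(G)$. Let $A$ be maximal among the subgroups of $H$ which contain $H\cap Z$ and act commutatively on $W$. It is normal in $H$. Let $v\in W$ be a common eigenvector for $A$, with character $\chi$. Commutators in $H$ act on $W$ as scalars. So an element of $H$ fixing $\chi$ commutes with $A$ on $W$, and hence lies in $A$. Therefore $\dim W\le[H:A]=|H\chi|$.

Let $Z_v$ be the stabilizer of $v$ in $Z$, and put
\[
\tilde A=\{g\in G: gv\in kZ\,v\}.
\]
This is a $v$-definable subgroup containing $AZ$, so it is normal. For $g,g'\in\tilde A$ we have $gg'v=g'gv$, so $\tilde A/Z_v$ is abelian. Apply Lemma \ref{spectrum} to $\tilde A/Z_v\trianglelefteq G/Z_v$, acting on the vectors fixed by $Z_v$. Any character in $\supp v$ restricts to $\chi$ on $A$. So $|H\chi|$ is bounded in terms of the type of $v$. By uniformity, $Q$ is good.

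By the first step, soluble groups are good. Finite groups are good by the abelian case and Remark \ref{closure}.

\emph{Boolean powers.} If $Q$ is a Boolean power, then $G$ is Cross. By Lemma \ref{envelope}, each finite soluble subgroup of $G$ lies in a soluble subgroup definable over boundedly many further parameters. By the soluble case and uniformity, there is $b$ such that $V$ is $b$-bounded over all finite soluble subgroups. This covers the $p$-subgroups, and Lemma \ref{soluble} bounds the simple subquotients for arbitrary finite subgroups.

Corollary \ref{series} and the first step now show that every definable group is good.
\end{proof}

\section{Cross varieties}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G=G_0\ge\dots\ge G_t=1$ be the series of Corollary \ref{series}, and let $H\le G$ be finite. The group $D_i=(H\cap G_i)/(H\cap G_{i+1})$ embeds $H$-equivariantly in $G_i/G_{i+1}$. By Fact \ref{KN}, it suffices to find two bounds independent of $H$. The first is on the order of the $H$-chief factors in $D_i$. The second, when $H$ has prime power order, is on the length of a series of $D_i$ whose factors are centralized by $H$.

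Both bounds are clear if $G_i/G_{i+1}$ is finite. If it is an elementary abelian $p$-group, they are given by Theorem \ref{modules}, as $D_i$ is trivial when $H$ is a $p'$-group.

Suppose that $G_i/G_{i+1}$ is a Boolean power of $F$ over $X$. With the family of supports of its elements, $X$ is a tame $G$-space. By Theorem \ref{orbits}, its orbits have size at most some $m$. Restrict the functions in $D_i$ to these orbits. We obtain $H$-invariant normal subgroups of $D_i$ of index at most $|F|^m$, with trivial intersection. So $|F|^m$ serves for both bounds.
\end{proof}

We end by collecting some consequences. The last one shows that nothing more can be said about the laws of an $\omega$-categorical group.

\begin{corollary}
\begin{enumerate}
\item Every $\omega$-categorical group $G$ has a nilpotent characteristic subgroup $N$ such that $G/N$ is a subdirect product of finite groups of bounded order.
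\item The locally nilpotent sections of an $\omega$-categorical group, definable or not, are nilpotent of bounded class.
\item The laws of an $\omega$-categorical group have a finite basis.
\item A non-trivial variety of groups is generated by an infinite $\omega$-categorical group if and only if it is generated by a finite group.
\end{enumerate}
\end{corollary}
\begin{proof}
We have shown that an $\omega$-categorical group $G$ lies in some $\mathfrak C(e,m,c)$, which gives (2). For (1), let $N$ be the intersection of the centralizers of the chief factors of $G$. Each of these centralizers has index at most $m!$. A maximal chain of normal subgroups of $G$ induces a central series on every finite subgroup of $N$, so $N$ is nilpotent by (2). Part (3) follows from the Oates--Powell theorem \cite{OP} that the laws of a finite group have a finite basis. For (4), let $A$ be a non-trivial finite group. The group of continuous functions from the Cantor space to $A$ has the same laws as $A$. It is interpretable in the countable atomless Boolean algebra, so it is $\omega$-categorical.
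\end{proof}

\appendix
\section{Two lemmas on finite groups}

Fix a finite field $k$ of characteristic $p$ and integers $e,m,c,b$. Let $H$ be a finite group in $\mathfrak C(e,m,c)$. The bounds below depend only on $k,e,m,c,b$.

\begin{lemma}\label{loewy}
There is $t$ such that $J(kH)^tV=0$ for every $b$-bounded $kH$-module $V$.
\end{lemma}
\begin{proof}
We may assume that $V$ is finite. Then $V\rtimes H$ lies in the variety $\mathfrak C(pe,\,m|k|^b,\,b+c)$, which is generated by a finite group $A$. So $V\rtimes H$ is a quotient of a subdirect product $L\le A_1\times\dots\times A_n$ of subgroups of $A$. Take a chief series $(A_{ij})_{0\le j\le|A|}$ of each $A_i$, allowing repetitions, and put $L_j=L\cap\prod_iA_{ij}$.

The group $L_j/L_{j+1}$ embeds $L$-equivariantly in $\prod_iA_{ij}/A_{i,j+1}$. Its projection to the abelian coordinates is a semisimple $\Z L$-module. The kernel of this projection has only non-abelian $L$-chief factors, as one sees by projecting to the other coordinates one at a time. Hence the $L_j$ induce a series of $V$ of length at most $|A|$ whose factors are semisimple $\F_pH$-modules. Since $J(kH)=k\otimes J(\F_pH)$, we may take $t=|A|$.
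\end{proof}

\begin{lemma}\label{soluble}
Suppose that $k$ is a splitting field for all sections of $H$. Let $W$ be a simple $kH$-module which is $b$-bounded over every soluble subgroup of $H$. Then $\dim W$ is bounded.
\end{lemma}
\begin{proof}
A soluble subgroup of a quotient of $H$ is the image of a soluble subgroup of $H$. So we may assume that $W$ is faithful, and we bound $|H|$. Let $D$ be the Fitting subgroup, and let $E=L_1\cdots L_t$ be the product of the components. The generalized Fitting subgroup $DE$ contains its centralizer, and $Z(E)\le D$. So it suffices to bound $|D|$ and $|E/Z(E)|$.

By Clifford's theorem, $W$ is semisimple over $D$, and the isomorphism types of its constituents form one $H$-orbit $O$. They have dimension at most $b$. For a Sylow subgroup $P$ the group $DP$ is soluble, so its orbits on $O$ have size at most $b$. As in the proof of Theorem \ref{orbits}, this gives $|O|\le b^e$. So $D$ embeds in $\GL_b(k)^{b^e}$.

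A simple constituent of $W$ over $E$ has the form $W_1\otimes\dots\otimes W_t$, with $W_i$ a simple $kL_i$-module. Consider the $i$ for which $W_i$ is non-trivial. There are two cases.
\begin{itemize}
\item Some $p$-element $g_i\in L_i$ acts non-trivially on $W_i$. These $g_i$ commute, and $\prod(g_i-1)$ is non-zero on the tensor product. So there are fewer than $b$ such $i$.
\item $L_i$ acts on $W_i$ as a non-abelian $p'$-group. Minimal non-abelian finite groups are soluble, so some soluble $S_i\le L_i$ has a simple constituent of dimension at least $2$ in $W_i$. The product of these $S_i$ is soluble, so there are at most $\log_2b$ such $i$.
\end{itemize}
Since $W$ is faithful and its constituents over $E$ are conjugate, every $H$-orbit of components contains some $L_i$ with $W_i$ non-trivial. So there are at most $2b$ orbits. Each of them gives a chief factor of $H$, and therefore $|E/Z(E)|\le m^{2b}$.
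\end{proof}

\end{document}
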